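# Diffeomorphic 4-dimensional 2-handlebodies need not be 2-equivalent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two diffeomorphic 4-dimensional 2-handlebodies that cannot be transformed into each other without introducing 3-handles. This proves the existence of 2-exotic pairs, a question that goes back to Gompf. A 2-handlebody determines an isotopy class of positive scalar curvature metrics on its double. We distinguish the two classes, modulo all diffeomorphisms of the handlebody, by comparing a wall-crossing formula with a knot surgery formula for one-parameter Seiberg–Witten invariants.

## 1. Introduction

All manifolds are smooth and oriented. A *2-handlebody* is a compact 4-manifold with a decomposition into handles of index at most 2. Two 2-handlebodies are *2-equivalent* if they are related by isotopies of attaching maps, handle slides, and creation or cancellation of pairs of index 0/1 and 1/2. Diffeomorphic 2-handlebodies are always related if pairs of index 2/3 are also allowed. Following Beliakova and De Renzi [BD], a *2-exotic pair* consists of 2-handlebodies that are diffeomorphic but not 2-equivalent.

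**Previous work.** Gompf [Go] conjectured in 1991 that certain handle decompositions of the 4-ball give 2-exotic pairs. The existence of any such pair is also referred to as Gompf's conjecture [BBDP].

Bobtcheva and Piergallini [BP] gave a complete algebraic presentation of 2-handlebodies up to 2-equivalence. Quantum invariants of 2-equivalence classes were constructed in [BM] and [BD], and further input data for them in [FM]. Detecting a 2-exotic pair is the main motivation of [BD], but none has been detected.

Examples are known when 1/2 pairs are forbidden as well. Distinct knots can have diffeomorphic traces [Ak1], and Barmak [Ba] disproved the unstabilized generalized Andrews–Curtis conjecture. Neither result obstructs 2-equivalence.

**Theorem.** *There are 2-handlebodies $Z_1$ and $Z_2$ that are orientation-preservingly diffeomorphic but not 2-equivalent. Each has one 0-handle, four 1-handles and four 2-handles, and has fundamental group $\mathbb Z$. Such pairs occur in infinitely many diffeomorphism types.*

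Diffeomorphic 2-handlebodies become 2-equivalent after boundary sums with enough copies of $S^2\times D^2$ [BD, Appendix C]. So we also obtain:

**Corollary.** *The functor from the Bobtcheva–Piergallini category $4\mathrm{HB}$ to its quotient by diffeomorphism is not faithful. The class of $S^2\times D^2$ is not cancellable in the monoid $4\mathrm{HB}(0,0)$.*

The group presentations given by $Z_1$ and $Z_2$ are stably Andrews–Curtis equivalent, so no invariant of their spines distinguishes them. We do not settle Gompf's conjecture for the 4-ball, and we do not decide whether the functors of [BD] distinguish $Z_1$ from $Z_2$.

**Method.** Knot surgery on a fishtail neighbourhood, using the figure-eight knot, produces a 2-handlebody with a symmetry $\Phi$. We compare a handle decomposition with its pullback by $\Phi$, after attaching two more handles to remove all symmetries of the boundary. This last step follows an idea of Akbulut and Ruberman [AR].

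A 2-equivalence would give a diffeomorphism $f$ of the double that preserves an isotopy class of positive scalar curvature (psc) metrics. As in Ruberman's work [Ru1, Ru2], this constrains the Seiberg–Witten invariants of $f$. The double has $b^+=1$, and the generating series of these invariants must equal a wall-crossing term, which is $u/(1+u)^2$ modulo 2. We show that the same series must be divisible by the Alexander polynomial of the knot, a contradiction.

## 2. The examples

Use coordinates $(s,m,\theta)$ on $T^3=(\mathbb R/\mathbb Z)^3$. For a knot $J\subset S^3$ with exterior $E_J$, put $P_J=S^1\times E_J$. Identify $\partial P_J$ with $T^3$ so that $s$ is the coordinate on $S^1$, the $m$-circles are meridians, and the $\theta$-circles are Seifert longitudes. For the unknot $U$ we have $P_U=T^2\times D^2$.

Let $N_J$ be obtained from $P_J$ by attaching a 2-handle along $c=\{0\}\times S^1\times\{0\}$, with framing $-1$ relative to the product framing. The boundary $Y=\partial N_J$ does not depend on $J$, and $\pi_1N_J=\mathbb Z$. The manifold $N_U$ is the fishtail neighbourhood. Knot surgery on it was studied by Akbulut [Ak2].

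Throughout, $K$ is the figure-eight knot. It is a 2-bridge knot, and its Alexander polynomial modulo 2 is
$$\Delta=u^{-1}+1+u .$$

**Lemma 1.** *The manifold $N_K$ has a decomposition with one 0-handle, three 1-handles, three 2-handles, and no other handles.*

*Proof.* Put $K$ in 2-bridge position, and let $\gamma$ be the tunnel joining the two lower arcs. Then $E_K$ is built from a collar of $\partial E_K$ by attaching a 1-handle along $\gamma$, two 2-handles whose cores are the upper bridge discs, and a 3-handle.

Let $\alpha$ be the attaching circle of one of these 2-handles. It consists of an arc along an upper bridge and an arc in the four-punctured bridge sphere. The belt circle of $\gamma$ cuts this sphere into two pairs of pants. Each is identified with the annulus of $\partial E_K$ around one lower arc, with a foot of $\gamma$ removed.

Put $\alpha$ in minimal position with the belt circle. Since $K$ is a knot, the upper bridge ends on different lower arcs. Therefore the arcs of $\alpha\cap\partial E_K$ that meet the first foot are:

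- one arc leading to the second foot;
- a band of parallel arcs from the first foot to itself, going once around the meridian.

Now take the product with the decomposition of $S^1$ into a 0-handle and a 1-handle. This builds $P_K$ from a collar of $T^3$ with one 1-handle, three 2-handles, three 3-handles and one 4-handle. The 1-handle is attached along balls $B_1,B_2\subset T^3$, and one 2-handle is attached along $\alpha$.

Let $V\subset T^3$ be a regular neighbourhood of the union of $B_1$ and the band. It is a solid torus disjoint from $B_2$. Its core is isotopic to $c$, and $\partial V$ meets $\alpha$ in one point.

Every framing of the core occurs as the surface framing of a longitude on $\partial V$. Choose a longitude that misses $\alpha$ and realizes the framing of $c$. Isotope $c$ to a push-off of this longitude, just outside $V$. In $Y$, the longitude then bounds a disc outside $V$ that misses $\alpha$ and $B_2$. The union of $V$ and a thickening of this disc is a ball $B\subset Y$. It contains $B_1$, misses $B_2$, and $\partial B$ meets $\alpha$ once.

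Build $N_K$ from $Y\times I$ by attaching the dual of the 2-handle along $c$, followed by the handles of $P_K$ listed above. The balls $B_i$ and the circle $\alpha$ miss $c$, so the 1-handle and the 2-handle along $\alpha$ can be attached first. They cancel, because $\partial B$ is isotopic to the belt sphere of the 1-handle. Three 2-handles, three 3-handles and a 4-handle remain. Turn this decomposition upside down. ∎

The figure-eight knot is invertible and amphichiral. So $E_K$ has an orientation-reversing diffeomorphism $\varphi$ equal to $(m,\theta)\mapsto(-m,\theta)$ on a collar of the boundary. The map
$$(s,y)\longmapsto(-s,\varphi(y)) \tag{1}$$
preserves the orientation of $P_K$, and restricts to $(s,m,\theta)\mapsto(-s,-m,\theta)$ on $T^3$. It reverses $c$ and preserves its framing. Hence it extends over the 2-handle $D^2\times D^2$, by a reflection in each factor, to a diffeomorphism
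$$\Phi:N_K\to N_K .$$
The same construction gives $\Phi_U:N_U\to N_U$, which agrees with $\Phi$ on $Y$.

**Lemma 2.** *There is a knot $\kappa\subset Y\#(S^1\times S^2)$, homotopic to $\kappa_0=S^1\times\{\mathrm{pt}\}$, with the following property. For all but finitely many framings, surgery on $\kappa$ gives a manifold $Y'$ all of whose diffeomorphisms are isotopic to the identity.*

*Proof.* By Kawauchi's theorem on almost identical imitations [Ka], every knot in a closed connected oriented 3-manifold is homotopic to a knot whose complement is hyperbolic with trivial isometry group. Choose such a knot $\kappa$.

For large framings, Thurston's Dehn surgery theorem shows that $Y'$ is hyperbolic and that the surgery core is its unique shortest geodesic. The isometry group of $Y'$ therefore embeds in that of the complement of $\kappa$ (see [Ko]), and is trivial. By Mostow rigidity and [GMT], every diffeomorphism of $Y'$ is isotopic to an isometry. ∎

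Let $C$ be the cobordism from $Y$ to $Y'$ consisting of a 1-handle and a 2-handle along $\kappa$. We take a large framing, whose parity is fixed in Lemma 4. Put
$$Z=N_K\cup_Y C .$$
Let $\mathcal H$ be the handle decomposition of Lemma 1. Define two 2-handlebodies with underlying manifold $Z$:

- $Z_1$ is given by $\mathcal H$, followed by the two handles of $C$.
- $Z_2$ is given by $\Phi^{-1}(\mathcal H)$, followed by the same two handles.

They are diffeomorphic and have the stated numbers of handles. The handles of $C$ cancel homotopically, so $\pi_1Z=\mathbb Z$ and the two group presentations are stably Andrews–Curtis equivalent. As the framing grows, the length of the shortest geodesic in $Y'$ tends to zero, so infinitely many diffeomorphism types occur.

It remains to prove that $Z_1$ and $Z_2$ are not 2-equivalent.

## 3. Positive scalar curvature on the double

Write $DW=W\cup_\partial\overline W$ for the double of $W$. Write $DF$ for the double of a diffeomorphism $F$, which we always take to preserve collars. A *psc class* on a closed manifold is a path component of its space of psc metrics.

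We use the Gromov–Lawson–Chernysh theorem [GL, EF]. For a framed sphere of codimension at least 3, consider the psc metrics that are a fixed product of a round metric and a torpedo metric on its tubular neighbourhood. The theorem says that their inclusion into the space of all psc metrics is a weak homotopy equivalence.

Surgery on such a sphere therefore gives a well-defined map on psc classes, natural under diffeomorphisms. The construction is local, so the maps for disjoint surgeries commute.

Attaching a 1-handle or a 2-handle to $W$ changes $DW$ by a surgery of codimension 4 or 3, respectively. Starting with a round $S^4$ for each 0-handle, a 2-handlebody $W$ thus determines a psc class $\mathfrak g(W)$ on $DW$.

**Lemma 3.** *If $W$ and $W'$ are 2-equivalent, there is an orientation-preserving diffeomorphism $F:W\to W'$ with $(DF)^*\mathfrak g(W')=\mathfrak g(W)$.*

*Proof.* Call such a diffeomorphism *good*. Good diffeomorphisms are closed under composition and inversion. They remain good when extended over handles attached by corresponding maps. So it suffices to consider moves of the handles attached last.

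Reordering disjointly attached handles does not change $\mathfrak g$. An isotopy of the last attaching map extends to an isotopy of the preceding handlebody, and a diffeomorphism isotopic to the identity is good. A handle slide is a combination of these two operations.

Creating a cancelling pair replaces $W$ by $W\natural B'$, where $B'$ is a ball made of a 0-handle and that pair. For a 0/1 pair, $DB'$ is a connected sum of two round spheres. For a 1/2 pair,
$$DB'=(S^1\times D^3)\cup(D^2\times S^2)=S^4$$
carries the class of the mixed torpedo metric, which is the round class by Walsh [Wa, Chapters 1 and 5].

In both cases the standard identification with $S^4$ commutes with the doubling reflection, so it is a double. Finally, connected sum with a round sphere does not change a psc class, since it replaces a torpedo disc by a torpedo disc. ∎

**Lemma 4.** *For one parity of the framing of $\kappa$, the following holds for every $W$ with boundary $Y$. There is a diffeomorphism*
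$$\Theta:D(W\cup C)\to DW,$$
*equal to the identity on both copies of $W$ away from a collar of $Y$, such that the two surgeries given by $C$ take every psc class $\mathfrak g$ on $DW$ to $\Theta^*\mathfrak g$.*

*Proof.* After the first surgery, $\kappa$ and $\kappa_0$ are homotopic circles in a 4-dimensional collar of $Y\#(S^1\times S^2)$. They are therefore isotopic in that collar. A circle in an oriented 4-manifold has two framings. Choose the parity so that the isotopy carries the framing of $\kappa$ to the standard framing of $\kappa_0$.

The isotopy does not change psc classes. After it, the two surgeries form the standard cancelling pair treated in Lemma 3. The resulting diffeomorphism does not depend on $\mathfrak g$. ∎

Writing $\mathfrak g=\mathfrak g(N_K,\mathcal H)$, we obtain
$$\mathfrak g(Z_1)=\Theta^*\mathfrak g,\qquad \mathfrak g(Z_2)=\Theta^*(D\Phi)^*\mathfrak g. \tag{2}$$

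## 4. Seiberg–Witten invariants of diffeomorphisms

### Marked manifolds

A *marking* of a closed connected 4-manifold $M$ is an embedding $T^2\times D^2\subset M$, with coordinates $(s,m)$ on $T=T^2\times\{0\}$,, such that:

1. $H_1(M)=\mathbb Z$ is generated by the $s$-circle, and the $m$-circle is null-homologous.
2. The intersection form is even and indefinite of rank 2, and $x=\mathrm{PD}[T]$ is primitive.
3. The spin structures of $M$ induce the periodic (non-bounding) spin structure on the $m$-circle of $T$.

Either copy of $P_U$ marks $DN_U$. Indeed, $DN_U$ is obtained from $T^2\times S^2$ by surgery on $c$, and its second homology is spanned by $T$ and $\{\mathrm{pt}\}\times S^2$. Condition 3 holds because the 2-handle is attached with odd framing. The two markings give the same class $x$.

If $M$ is marked, let $M_K$ be the result of replacing $P_U=T^2\times D^2$ by $P_K$. This preserves homology and spin structures. So $M_K$ is marked by a parallel copy of $T$ near $\partial P_K$.

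A diffeomorphism $f$ of $M$ has *type $\pm$* if on a neighbourhood of the marking it is
$$(s,m,z)\mapsto(\pm s,\pm m,z).$$
Such an $f$ induces a diffeomorphism $f_K$ of $M_K$ of the same type. We extend over $P_K$ by the identity for type $+$, and by (1) for type $-$.

### The invariants

Let $G(M)$ be the group of orientation-preserving diffeomorphisms fixing $x$. Let $\mathfrak s_k$ be the spin$^c$ structure with $c_1=2kx$. Since $\chi(M)=2$ and $\sigma(M)=0$, its Seiberg–Witten moduli space has expected dimension $-1$, and its Dirac operators have index 0.

A *parameter* is a pair $p=(g,\eta)$ of a metric and a real self-dual 2-form. The equations are
$$D_A\psi=0,\qquad F_A^+=q(\psi)+i\eta,$$
where $A$ is a connection on the determinant line and $q$ is the usual quadratic map. Let $h_g$ be the self-dual harmonic form with $h_g^2=1$ and $x\cdot h_g>0$. Reducible solutions exist exactly when
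$$4\pi k\,x\cdot h_g+\int_M\eta\wedge h_g=0 .$$
This wall divides the parameter space into two chambers $\Pi_k^\pm$, according to the sign of the left side. Both are contractible and preserved by $G(M)$.

For $f\in G(M)$, choose a generic $p\in\Pi_k^\pm$ and a generic path from $p$ to $f^*p$ in that chamber. Let $SW_k^\pm(f)\in\mathbb F_2$ be the number of solutions along the path, modulo gauge. This is Ruberman's invariant [Ru1], taken in a chamber as in [LL]. The usual cobordism argument shows that it is independent of the choices. Concatenating paths shows that it is a homomorphism. Put
$$S(f)=\sum_{k\in\mathbb Z}SW_k^-(f)\,u^k,\qquad w_k(f)=SW_k^+(f)+SW_k^-(f).$$
These are additive in $f$. They are unchanged under conjugation by orientation-preserving diffeomorphisms of marked manifolds that respect $x$.

**Lemma 5.** *Let $f\in G(M)$.*

*(a) $SW_k^+(f)=0$ for $k\gg0$, and $SW_k^-(f)=0$ for $k\ll0$.*

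*(b) If $f$ fixes a psc class, then $SW_k^+(f)=0$ for $k\ge0$, and $SW_k^-(f)=0$ for $k\le0$.*

*Proof.* The parameter $(g,0)$ lies in $\Pi_k^+$ for $k>0$ and in $\Pi_k^-$ for $k<0$.

Along a fixed path of metrics from $g$ to $f^*g$, the Weitzenböck formula bounds $\|F_A^+\|_{L^2}$ independently of $k$. Since $c_1^2=0$, it also bounds $\|F_A\|_{L^2}$. So only finitely many $k$ admit solutions, which proves (a).

For (b), choose a path $g_t$ of psc metrics. There are no irreducible solutions for sufficiently small $\eta$. Use $\eta=0$ when $k\ne0$, and $\eta=\pm\varepsilon h_{g_t}$ when $k=0$. ∎

### Wall crossing

Let $J_f$ be the mapping torus of the action of $f$ on the circle $H^1(M;\mathbb R)/H^1(M;\mathbb Z)$. The reducible solutions along a path in the wall from $p$ to $f^*p$ form a copy of $J_f$.

Their Dirac operators have index 0, so constant gauge transformations act trivially on the determinant lines. These lines therefore form a complex line bundle $\mathcal L_k$ over $J_f$. The families wall-crossing formula [LL, BK] says in this case that
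$$w_k(f)=\langle c_1(\mathcal L_k),[J_f]\rangle\pmod2. \tag{3}$$

We recall the reason. Join paths in the two chambers by a generic square of parameters, whose other two sides correspond under $f$. The irreducible solutions over the square form a 1-manifold. It has one end for each reducible whose Dirac operator has kernel, and these reducibles are the zeros of the determinant section.

**Lemma 6.** *If $f$ has type $+$, then $w_k(f)=w_0(f)$. If $f$ has type $-$, then $w_k(f)=w_0(f)+k$.*

*Proof.* The restriction $H^1(M;\mathbb F_2)\to H^1(T;\mathbb F_2)$ is injective, and $\pm\mathrm{id}$ preserves every spin structure on $T$. So $f$ preserves the spin structures of $M$. Choose a fibrewise spin structure on the mapping torus of $f$.

The mapping torus of $f|_T$ is a submanifold of codimension 2 with trivial normal bundle. Let $i$ be its inclusion, and let $L$ be the complex line bundle dual to it. In K-theory, $L-1=i_!(1)$ and $i^*L=1$.

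Let $\mathcal P$ be the universal family of fibrewise flat line bundles parametrized by $J_f$, normalized at a fixed point of $f$ on $T$. Then $\mathcal L_k$ is the determinant line of the Dirac operator twisted by $L^k\otimes\mathcal P$. Since $L^{k+1}-L^k=i_!(1)$, the families index theorem gives
$$c_1(\mathcal L_{k+1})-c_1(\mathcal L_k)=c_1(\mathcal L_T),$$
where $\mathcal L_T$ is the determinant line of the Dirac operators on the flat torus $T$, twisted by $\mathcal P$.

A twisted Dirac operator on a flat torus is invertible unless the total holonomy on spinors is trivial. The holonomy along $m$ is always trivial, by conditions 1 and 3. The holonomy along $s$ goes once around $U(1)$ in each fibre of $J_f\to S^1$.

So the determinant section vanishes exactly along a circle $\beta\subset J_f$ that meets each fibre once. It vanishes to first order, since on the constant Fourier mode the operator is a nonzero multiple of the holonomy parameter.

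Let $\ell$ be the real line bundle dual to $\beta$. Dividing the determinant section by a section of $\ell$ that cuts out $\beta$ shows that $\mathcal L_T\cong\ell\otimes\mathbb C$. Hence
$$\langle c_1(\mathcal L_T),[J_f]\rangle=\beta\cdot\beta\pmod 2 .$$
For type $+$, the surface $J_f$ is a torus and $\beta\cdot\beta=0$. For type $-$, it is a Klein bottle and $\beta$ is one-sided, so $\beta\cdot\beta=1$. Now apply (3). ∎

For $f$ of either type, Lemmas 5(a) and 6 show that the coefficients of $S(f)$ vanish for $k\ll0$ and are 2-periodic for $k\gg0$. Thus
$$(1+u)^2S(f)\in\mathbb F_2[u^{\pm1}]. \tag{4}$$

## 5. Knot surgery in a one-parameter family

**Proposition 7.** *If $f$ has type $+$ or $-$, then $S(f_K)=\Delta\cdot S(f)$.*

We use two results from gauge theory.

- **Compactness and gluing.** Suppose the perturbed equations on a separating 3-manifold have a single solution, which is irreducible and nondegenerate, and there is no nonconstant finite-energy trajectory. Then the cylindrical-end moduli spaces of the two sides are compact below each energy bound. If they are regular, then for a long neck the solutions of a given energy correspond bijectively to pairs of solutions on the two sides with that total energy. See [KM, §§19, 24, 26, 29], and [Ta] for $T^3$.
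- **Knot surgery on $K3$** [FS]. The Seiberg–Witten series of $K3$ is 1. After knot surgery on an elliptic fibre $T$ it is the Alexander polynomial, where $u^k$ records $c_1=2k\,\mathrm{PD}[T]$.

*Proof.* Write $M=Q\cup_{T^3}P_U$ and $M_K=Q\cup_{T^3}P_K$. We stretch the neck, using the same data on $Q$ in both manifolds.

**Step 1: the perturbation.** Choose a closed 2-form $\omega$ on $M$ equal to $-ds\wedge dm$ near $P_U$. Extend $\omega|_Q$ over $P_K$ as $-ds\wedge a$, where $a$ is a closed 1-form on $E_K$ equal to $dm$ near the boundary.

On each manifold, let $\omega_t$, $0\le t\le1$, be the linear path from $\omega$ to its pullback by $f$ or $f_K$. It equals $-ds\wedge dm$ on the neck, and $\omega_t\wedge\omega_t=0$ on $P_U$ and $P_K$.

An isometry of the rank-two lattice that fixes $x$ is the identity, so $[\omega_t]$ is constant. The number $e=\int\omega_t\wedge\omega_t$ is therefore independent of $t$, and is the same for $M$ and $M_K$.

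**Step 2: the neck.** Every $\mathfrak s_k$ has $c_1=0$ on $T^3$. For any flat metric on $T^3$, the three-dimensional equations with this perturbation have exactly one solution up to gauge. Indeed, the curvature is exact, hence orthogonal to the parallel form $\omega$. The integrated Weitzenböck formula then shows that the connection is flat and the spinor is parallel and nonzero. This solution is nondegenerate [Ta].

Call a flat metric *irrational* if the plane $\partial_\theta^\perp$ is not tangent to a closed 2-torus. We claim that such a metric has no nonconstant finite-energy trajectory.

The parallel form $\omega^+$ defines a flat Kähler structure on $\mathbb R\times T^3$. Choose its sign so that the limiting spinor has type $(0,0)$, and write $\psi=(\psi_0,\psi_2)$. The component $\psi_2$ decays exponentially at both ends. So the usual integration by parts for Kähler surfaces applies, and shows that $\psi_2=0$ and $\psi_0$ is holomorphic.

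The zero set of $\psi_0$ is a compact complex curve. The $\mathbb R$-coordinate is harmonic on each component, hence constant. Each component is therefore a closed leaf of $\partial_\theta^\perp$, and there are none. So $\psi_0$ has no zeros, the trajectory has trivial relative Chern class, and its energy is zero. This proves the claim.

The plane $\partial_\theta^\perp$ is the graph of a linear function of $(s,m)$. Irrationality means that its two coefficients lie in $\mathbb R^2\setminus\mathbb Q^2$. The map $f$ fixes or negates these coefficients. Moving along a circle that misses $\mathbb Q^2$, we find a smooth path of irrational flat metrics whose endpoint is the pullback of its starting point.

Extend this to a path of metrics on each of $M$ and $M_K$ with the same endpoint property, agreeing on $Q$. Insert a neck of length $R$. Use the perturbations $\eta_t=\omega_t^++\eta_t'$, where $\eta_t'$ is generic, supported off the neck, and also satisfies the endpoint condition.

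**Step 3: the chamber.** Up to sign, $x$ is represented by $d\rho\wedge d\theta$, where $\rho$ increases from 0 to 1 along the neck. This form has $L^2$-norm $O(R^{-1/2})$. Hence $x\cdot h_g\to0$ as $R\to\infty$, uniformly in $t$.

Choose a class $y$ with $y^2=0$ and $x\cdot y=1$, and write $[h_g]=\lambda x+\mu y$. Then $\mu\to0^+$ and $2\lambda\mu=1$, so $\lambda\to\infty$. Since $[\omega_t]\cdot x=-1$, we get $[\omega_t]\cdot h_g\to-\infty$. The term $\int\eta_t'\wedge h_g$ stays bounded.

So for fixed $k$ and large $R$, the path lies in $\Pi_k^-$. It therefore computes $SW_k^-$.

**Step 4: counting solutions.** On either closed manifold, the Mayer–Vietoris map $H^1(T^3)\to H^2$ has image $\mathbb Zx$. Thus the $\mathfrak s_k$ are exactly the spin$^c$ structures whose restrictions to both sides agree with those of $\mathfrak s_0$. We use these restrictions on the cylindrical-end pieces.

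Define the topological energy of a solution by
$$\mathcal E(A)=-\frac1{8\pi}\int(iF_A+\omega_t)\wedge(iF_A+\omega_t).$$
It is additive under gluing, and bounded below on each piece uniformly in $t$. For $\mathfrak s_k$ on either closed manifold it equals $k-e/8\pi$.

For regular data at time $t$ and $P\in\{P_U,P_K\}$, put
$$n_t(P)=\sum u^{\mathcal E(A)},$$
summed over the isolated solutions on $P$ with its cylindrical end. This lies in the Novikov field over $\mathbb F_2$ with real exponents.

To compare these two counts, glue each piece to the complement $X$ of a fibre neighbourhood in $K3$. Extend the neck form to a closed form on $X$, and choose generic data there. The gluing theorem and [FS] give, for some real number $r$,
$$n(X)\,n_t(P_U)=u^r,\qquad n(X)\,n_t(P_K)=u^r\Delta .$$
The index on each piece is independent of the energy, because $c_1=0$ on $T^3$. The indices on $X$ and $P$ add to zero, and neither can be negative since the closed invariants are nonzero. So they vanish. It follows that the index on $Q$ is $-1$, and that
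$$n_t(P_K)=\Delta\,n_t(P_U). \tag{5}$$

The pairs $(t,A)$, with $A$ a solution on $Q$ at time $t$, form a regular 0-manifold that is finite below each energy bound. Choose the data on $P_U$ and $P_K$ to be regular at the countably many times that occur.

At such a pair, the linearization on $Q$, with $t$ included as a variable, is invertible. So is the linearization at each solution on $P$. The gluing is therefore unobstructed, and gives
$$u^{-e/8\pi}S(f)=\sum_{(t,A)}u^{\mathcal E(A)}n_t(P_U),\qquad
u^{-e/8\pi}S(f_K)=\sum_{(t,A)}u^{\mathcal E(A)}n_t(P_K).$$
Each coefficient involves only finitely many terms. The proposition follows from (5). ∎

Together with (4), this shows that for $f$ of either type,
$$(1+u)^2S(f_K)\in\Delta\cdot\mathbb F_2[u^{\pm1}]. \tag{6}$$

## 6. Proof of the theorem

Suppose that $Z_1$ and $Z_2$ are 2-equivalent. Lemma 3 gives an orientation-preserving diffeomorphism $F$ of $Z$ with
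$$(DF)^*\mathfrak g(Z_2)=\mathfrak g(Z_1).$$
By Lemma 2, we may isotope $F$ to be the identity near $\partial Z$. Then $DF=f_1f_2$, where
$$f_1=F\cup\mathrm{id},\qquad f_2=\mathrm{id}\cup F .$$
Put $f_0=D\Phi$. By (2), the diffeomorphism
$$f=f_0\circ\Theta f_1f_2\Theta^{-1}$$
of $DN_K$ fixes the psc class $\mathfrak g$.

By Lemma 4 applied to $N_U$, either copy of $P_U$ marks $D(N_U\cup C)$. Both $DN_K$ and $DZ$ are thus obtained from marked manifolds by two knot surgeries, one in each half. The diffeomorphism $\Theta$ respects the class $x$.

Each $f_i$ has the form considered in Proposition 7:

- The map $f_0$ is induced by the type $-$ diffeomorphism $\Phi_U\cup\Phi$ of $N_U\cup\overline{N_K}$.
- The map $f_1$ is induced by the type $+$ diffeomorphism $F\cup\mathrm{id}$ of $Z\cup\overline{N_U\cup C}$, marked in the second half.
- The map $f_2$ is induced in the same way, with the halves exchanged.

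By (6) and additivity,
$$(1+u)^2S(f)\in\Delta\cdot\mathbb F_2[u^{\pm1}]. \tag{7}$$

Exactly one of the $f_i$ has type $-$. So Lemma 6 and additivity give $w_k(f)=w_0(f)+k$.

Since $f$ fixes a psc class, Lemma 5(b) applies. It gives $w_0(f)=0$, and
$$SW_k^-(f)=\begin{cases}0,&k\le0,\\ w_k(f)=k \bmod 2,&k>0.\end{cases}$$
Therefore
$$S(f)=u+u^3+u^5+\cdots,\qquad (1+u)^2S(f)=u .$$
By (7), $u^{-1}+1+u$ divides $u$ in $\mathbb F_2[u^{\pm1}]$, which is false. Hence $Z_1$ and $Z_2$ are not 2-equivalent. ∎

## References

[Ak1] S. Akbulut, *On 2-dimensional homology classes of 4-manifolds*, Math. Proc. Cambridge Philos. Soc. 82 (1977).

[Ak2] S. Akbulut, *A fake cusp and a fishtail*, Turkish J. Math. 23 (1999).

[AR] S. Akbulut and D. Ruberman, *Absolutely exotic compact 4-manifolds*, Comment. Math. Helv. 91 (2016).

[BK] D. Baraglia and H. Konno, *On the Bauer–Furuta and Seiberg–Witten invariants of families of 4-manifolds*, J. Topol. 15 (2022).

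[Ba] J. A. Barmak, *A counterexample to a strong version of the Andrews–Curtis conjecture*, arXiv preprint (2018).

[BBDP] A. Beliakova, I. Bobtcheva, M. De Renzi and R. Piergallini, *Algebraic presentation of 4-dimensional 2-handlebodies and 3-dimensional cobordisms*, arXiv:2312.15986.

[BD] A. Beliakova and M. De Renzi, *Kerler–Lyubashenko functors on 4-dimensional 2-handlebodies*, arXiv:2105.02789.

[BM] I. Bobtcheva and M. G. Messia, *HKR-type invariants of 4-thickenings of 2-dimensional CW complexes*, Algebr. Geom. Topol. 3 (2003).

[BP] I. Bobtcheva and R. Piergallini, *On 4-dimensional 2-handlebodies and 3-manifolds*, J. Knot Theory Ramifications 21 (2012).

[EF] J. Ebert and G. Frenck, *The Gromov–Lawson–Chernysh surgery theorem*, Bol. Soc. Mat. Mex. 27 (2021).

[FM] Q. Faes and M. Manko, *Non-factorizable ribbon Hopf algebras*, arXiv:2503.19532.

[FS] R. Fintushel and R. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998).

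[GMT] D. Gabai, G. R. Meyerhoff and N. Thurston, *Homotopy hyperbolic 3-manifolds are hyperbolic*, Ann. of Math. 157 (2003).

[Go] R. Gompf, *Killing the Akbulut–Kirby 4-sphere, with relevance to the Andrews–Curtis and Schoenflies problems*, Topology 30 (1991).

[GL] M. Gromov and H. B. Lawson, *The classification of simply connected manifolds of positive scalar curvature*, Ann. of Math. 111 (1980).

[Ka] A. Kawauchi, *Almost identical imitations of (3,1)-dimensional manifold pairs*, Osaka J. Math. 26 (1989).

[Ko] S. Kojima, *Isometry transformations of hyperbolic 3-manifolds*, Topology Appl. 29 (1988).

[KM] P. Kronheimer and T. Mrowka, *Monopoles and Three-Manifolds*, Cambridge University Press, 2007.

[LL] T.-J. Li and A.-K. Liu, *Family Seiberg–Witten invariants and wall crossing formulas*, Comm. Anal. Geom. 9 (2001).

[Ru1] D. Ruberman, *An obstruction to smooth isotopy in dimension 4*, Math. Res. Lett. 5 (1998).

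[Ru2] D. Ruberman, *Positive scalar curvature, diffeomorphisms and the Seiberg–Witten invariants*, Geom. Topol. 5 (2001).

[Ta] C. H. Taubes, *The Seiberg–Witten invariants and 4-manifolds with essential tori*, Geom. Topol. 5 (2001).

[Wa] M. Walsh, *Metrics of positive scalar curvature and generalised Morse functions, Part I*, Mem. Amer. Math. Soc. 209 (2011).
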